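# Wild quotients of prime order: the conjectures of Király–Lütkebohmert and Lorenzini–Schröer

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\sigma$ be an automorphism of prime order $p$ of a regular local ring $B$, and let $A=B^\sigma$. We show that $\operatorname{End}_A(B)$ has a $B$-basis consisting of the powers of one operator. We deduce the conjecture of Király and Lütkebohmert: $A$ is regular if and only if the ideal of the fixed scheme is principal. We also give the necessary and sufficient condition for $A$ to be toric that Totaro asked for. In dimension two we prove the conjecture of Lorenzini and Schröer on discriminants of wild quotient singularities, and we settle the case $p=2$ as well.

## 1. Introduction

Throughout, $(B,\mathfrak m,k)$ is a regular local ring of dimension $d$, $\sigma$ is an automorphism of $B$ of prime order $p$, and $A=B^\sigma$. Mixed characteristic is allowed. We do not assume that $A$ is noetherian or that $B$ is finite over $A$.

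Let $I$ be the ideal generated by $(\sigma-1)B$. It defines the fixed scheme. Let $e$ be a greatest common divisor of the elements of $I$, and put
$$D=e^{-1}(\sigma-1)\colon B\to B,\qquad J=e^{-1}I .$$
Thus $J$ is generated by $D(B)$, and $I$ is principal if and only if $J=B$.

### Regular quotients

Király and Lütkebohmert [KL, Theorem 2] proved that $A$ is regular if $I$ is principal. They conjectured the converse and proved it for $p\le 3$. For $p\neq\operatorname{char}k$ the converse follows from Serre's theorem [Se]. Wewers asked the same question [We, Question 1.7], and records a two-dimensional special case due to Király [We, Example 1.10].

**Theorem A.** *The ring $A$ is regular if and only if $I$ is principal.*

### Toric quotients

A *$\mu_p$-quotient singularity of type $\frac1p(b_1,\dots,b_d)$* is the degree zero part of a $\mathbb Z/p$-graded regular local ring that has homogeneous regular parameters of degrees $b_1,\dots,b_d$ and residue field in degree zero. We call a local ring *toric* if it has a flat local extension that is log regular in Kato's sense [Ka]. This includes the Zariski, étale and formal versions of the notion.

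Totaro [To, Theorem 2.2] gave a sufficient condition for $A$ to be a $\mu_p$-quotient singularity. It requires a perfect residue field, an element $f\ne0$ with $D(f)\in fB^\times$, and $p\in e^{p-1}\mathfrak m$. In [To, §2] he asks for a broader condition, "perhaps necessary and sufficient", and whether the last hypothesis can be omitted. Theorem B answers the first question and Proposition 3.1 the second.

If $I$ is not principal, then $D$ induces a $k$-linear endomorphism $\varphi$ of $\mathfrak m/\mathfrak m^2$.

**Theorem B.** *Suppose that $\operatorname{char}k=p$ and that $I$ is not principal. The following are equivalent.*

1. *$\varphi$ is not nilpotent.*
2. *Some local, essentially étale extension of $A$ is a $\mu_p$-quotient singularity.*
3. *$A$ is toric.*
4. *$A$ is noetherian and is a splinter, that is, a direct summand of every finite extension ring.*
5. *$A$ is a direct summand of the $A$-module $B$.*

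*In this case the eigenvalues of $\varphi$ are $\gamma b_1,\dots,\gamma b_d$ with $\gamma\in\bar k^\times$ and $b_i\in\mathbb F_p$, and the singularity has type $\frac1p(b_1,\dots,b_d)$.*

For recent results on the splitting condition in other settings, see [Vi] for actions that are free in codimension one and [Ch] for linear actions.

### Surfaces

**Theorem C.** *Let $B$ be complete of dimension two, with $k$ algebraically closed of characteristic $p$ and $\sigma$ trivial on $k$. Starting from $\operatorname{Spec}B$, repeatedly blow up the closed points whose images in the quotient are not toric. This process stops after finitely many steps.*

In this situation, the intersection matrix of a resolution of $\operatorname{Spec}A$ has determinant $\pm p^s$, where $s$ does not depend on the resolution (see [Lo]). We call $s$ the *exponent*. The action is *ramified precisely at the origin* if $I$ is $\mathfrak m$-primary.

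For such actions on $k[[u,v]]$, Lorenzini and Schröer [LS2, Introduction] record that all exponents were known to occur except $s=0$ and $s\equiv1\pmod p$. For odd $p$ they realize the missing exponents by actions that are ramified along a curve. They conjecture [LS2, 0.1], with supporting examples, that for odd $p$ every exponent arises from an action ramified precisely at the origin.

**Theorem D.** *Let $k$ be algebraically closed of characteristic $p$. Consider the $k$-automorphisms of order $p$ of $k[[u,v]]$ that are ramified precisely at the origin. If $p$ is odd, every integer $s\ge0$ is the exponent of one of them. If $p=2$, their exponents are exactly the even integers $s\geq 0$.*

### Method and credits

The method resembles Gil-Muñoz's work [GM] on degree $p$ extensions of $p$-adic fields. He spans the associated order by rescaled powers of a single operator $\Psi$ satisfying the Tate–Oort equation $\Psi^p=\lambda\Psi$ [TO]. He then reads off the module structure modulo the maximal ideal.

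We do something similar in any dimension, for the associated order of $B$ in the twisted group algebra, which is $\operatorname{End}_A(B)$. The rescaled operator is $D$. In the toric case the Tate–Oort equation reappears modulo $\mathfrak m$.

The ideas borrowed from other papers are as follows.

- For $e=1$, Theorem 2.2 is a theorem of Auslander [Au]. For a linear reflection, $D$ is a Demazure operator [De].
- Lemma 2.1(ii) is, for domains, in [KL] and [To].
- The auxiliary $\mu_p$-torsor in Proposition 3.1 is Totaro's idea. We use a different torsor.
- The proof of Theorem C is modelled on the reduction of singularities of plane vector fields [Sei], [vdE].
- The actions in §5 are of the type introduced in [Ar] and [LS1]. Their parameters are suggested by the Brieskorn singularities of [LS2].

## 2. The associated order

We use the twisted Leibniz rule
$$D(ab)=\sigma(a)D(b)+D(a)b=aD(b)+bD(a)+eD(a)D(b).\tag{2.1}$$
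By induction on $i$, we also have
$$D^i=\frac{1}{e\,\sigma(e)\cdots\sigma^{i-1}(e)}\,\sigma^i+\sum_{l<i}c_{il}\,\sigma^l,\tag{2.2}$$
with coefficients $c_{il}$ in the total ring of fractions. Hence, for any elements $b_0,\dots,b_{p-1}$,
$$\det\bigl(D^ib_j\bigr)_{0\le i,j<p}=\det\bigl(\sigma^ib_j\bigr)_{0\le i,j<p}\cdot\prod_{i=1}^{p-1}\frac1{e\,\sigma(e)\cdots\sigma^{i-1}(e)}.\tag{2.3}$$
These formulas also hold in the setting of the next lemma.

**Lemma 2.1.** *Let $T$ be a local ring with an automorphism $\sigma$ such that $\sigma^p=1$. Let $e\in T$ be a non-zero-divisor with $(\sigma-1)T\subset eT$, and put $D=e^{-1}(\sigma-1)$. Suppose that $D(w)$ is a unit for some $w\in T$. Then:*

(i) *the matrix $(D^i(w^j))_{0\le i,j<p}$ is invertible over $T$;*

(ii) *$T=\bigoplus_{j=0}^{p-1}T^\sigma w^j$;*

(iii) *every ideal $\mathfrak a$ with $D\mathfrak a\subset\mathfrak a$ equals $\bigoplus_{j=0}^{p-1}(\mathfrak a\cap T^\sigma)w^j$.*

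*Proof.* The ideal $eT$ is generated by $(\sigma-1)T$, so it is $\sigma$-stable. Thus $\sigma(e)\in eT^\times$, and $e\mathfrak m_T$ is $\sigma$-stable too.

Let $\tau=\sigma^i$ with $0<i<p$. Then $\tau w-w$ is a sum of conjugates of $\sigma w-w$, so it lies in $eT$. Since $p$ is prime, $\sigma$ is a power of $\tau$, so $\sigma w-w$ is a sum of conjugates of $\tau w-w$. Therefore $\tau w-w\notin e\mathfrak m_T$.

It follows that $\sigma^iw-\sigma^jw\in eT^\times$ whenever $i\not\equiv j\pmod p$. The Vandermonde determinant $\det(\sigma^i(w)^j)$ is thus $e^{p(p-1)/2}$ times a unit, and (2.3) gives (i).

For $b\in T$ there are unique $a_0,\dots,a_{p-1}\in T[1/e]$ with
$$\sigma^i(b)=\sum_j a_j\,\sigma^i(w)^j\qquad\text{for all } i\in\mathbb Z/p .$$
Applying $\sigma$ and using uniqueness shows that the $a_j$ are invariant. Hence $D^ib=\sum_ja_jD^i(w^j)$. By (i), each $a_j$ is a $T$-linear combination of $b,Db,\dots,D^{p-1}b$. So $a_j\in T^\sigma$, and $a_j\in\mathfrak a$ if $b\in\mathfrak a$. Uniqueness also shows that the $w^j$ are independent over $T^\sigma$. This proves (ii) and (iii). ∎

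Let $L=\operatorname{Frac}B$ and $K=L^\sigma$, and write $\operatorname{Nm}(b)=\prod_{i=0}^{p-1}\sigma^i(b)$. Clearing denominators with norms shows that $K=\operatorname{Frac}A$ and $L=K\otimes_AB$. Therefore
$$\operatorname{End}_A(B)=\{\theta\in\operatorname{End}_K(L):\theta(B)\subset B\}.$$

**Theorem 2.2.** $\operatorname{End}_A(B)=B\oplus BD\oplus\dots\oplus BD^{p-1}$.

*Proof.* By Galois theory and (2.2), the operators $1,D,\dots,D^{p-1}$ form a left $L$-basis of $\operatorname{End}_K(L)$. They preserve $B$.

Conversely, let $\theta=\sum c_iD^i$ preserve $B$, with $c_i\in L$. Let $\mathfrak p$ be a prime of $B$ of height one. We claim that there are $b_0,\dots,b_{p-1}\in B$ with $\det(D^ib_j)\notin\mathfrak p$. Given this, Cramer's rule applied to $\sum_ic_iD^i(b_j)\in B$ gives $c_i\in B_{\mathfrak p}$. As $B$ is normal and $\mathfrak p$ is arbitrary, $c_i\in B$.

Suppose that $e\in\mathfrak p$. Then $I\subset\mathfrak p$, so $\sigma$ preserves $\mathfrak p$ and acts on $B_{\mathfrak p}$, with $(\sigma-1)B_{\mathfrak p}\subset eB_{\mathfrak p}$. Since $e$ is a greatest common divisor, some $w\in B$ has $Dw\notin\mathfrak p$. By Lemma 2.1(i) we can take $b_j=w^j$.

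Suppose that $e\notin\mathfrak p$. Then $I=eJ\not\subset\mathfrak p$. For $0<i<p$, the set $(\sigma^i-1)B$ also generates $I$. So the $p$ homomorphisms $B\to\operatorname{Frac}(B/\mathfrak p)$ induced by the $\sigma^i$ are distinct. By Dedekind's lemma they are linearly independent, so there are $b_j$ with $\det(\sigma^ib_j)\notin\mathfrak p$. The conjugates of $e$ are associates of $e$, because $I$ is $\sigma$-stable. The claim now follows from (2.3). ∎

**Corollary 2.3.** *The characteristic polynomial $\chi(Z)$ of the $K$-linear map $D\colon L\to L$ lies in $A[Z]$.*

*Proof.* The identity $\chi(D)=0$ expresses $D^p$ in the basis $1,\dots,D^{p-1}$ with coefficients in $K$. By Theorem 2.2 these coefficients lie in $B\cap K=A$. ∎

**Proof of Theorem A.** If $I$ is principal, then some $Dw$ is a unit, so $B$ is free over $A$ by Lemma 2.1. Hence $A$ is noetherian and regular, by faithfully flat descent [Ma, Theorem 23.7]. This is the direction proved in [KL].

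Now let $A$ be regular. Then $B$ is finite over $A$, being the integral closure of a normal noetherian domain in a finite separable extension. A regular system of parameters of $A$ is a system of parameters of $B$, hence a $B$-regular sequence. By the Auslander–Buchsbaum formula, $B$ is free over $A$, of rank $p\geq2$.

Since $1\notin\mathfrak m_AB$, the element $1$ is part of a basis. So there is $\theta\in\operatorname{End}_A(B)$ that kills $1$ and sends another basis element to $1$. Write $\theta=\sum c_iD^i$ with $c_i\in B$. Then $c_0=\theta(1)=0$, so $\theta(B)\subset J$. Hence $1\in J$, and $I$ is principal. ∎

**Remark 2.4.** Theorem A fails for automorphisms of order $4$. In characteristic $2$, let $\sigma$ act on $B=k[[t,x,y]]$ by $(t,x,y)\mapsto(t,\,x+t^2,\,y+tx)$. Then $I=(t^2,tx)$ is not principal. However, $B^{\sigma^2}=k[[t,x,y^2+t^3y]]$, and the fixed ideal of $\sigma$ on this ring is $(t^2)$. So $B^\sigma$ is regular.

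## 3. Toric quotients

In this section $\operatorname{char}k=p$. The next result is Totaro's criterion without the hypotheses that $p\in e^{p-1}\mathfrak m$ and that $k$ is perfect. In it, $e$ need not be a greatest common divisor of $I$.

**Proposition 3.1.** *Let $e,f\in B$ be nonzero elements with $(\sigma-1)B\subset e\mathfrak m$ and $\sigma(f)=(1+e)f$. Then there are regular parameters $x_1,\dots,x_d$ of $B$ and integers $0\le b_i<p$ such that*
$$\sigma(x_i)=(1+e)^{b_i}x_i ,$$
*and $A$ is a $\mu_p$-quotient singularity of type $\frac1p(b_1,\dots,b_d)$.*

*Proof.* The automorphism $\sigma$ is trivial on $k$, and $\operatorname{Nm}(1+e)=1$. So $(1+\bar e)^p=1$ in $k$, which gives $e\in\mathfrak m$. The element $\delta=\operatorname{Nm}(f)/f^p$ is a unit of $B$, and $\sigma(\delta)=(1+e)^{-p}\delta$. Put
$$T=B[w]/(w^p-\delta),\qquad \sigma(w)=(1+e)^{-1}w .$$
This extends $\sigma$ to $T$, and $\sigma^p=1$ because $\operatorname{Nm}(1+e)=1$.

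The ring $T$ is free over $B$, so $e$ is a non-zero-divisor in $T$. It is local, since $T/\mathfrak mT=k[w]/(w^p-\bar\delta)$ is local. The operator $D=e^{-1}(\sigma-1)$ preserves $T$, and $Dw=-w/(1+e)$ is a unit. By Lemma 2.1, $T$ is free over $S=T^\sigma$ with basis $1,w,\dots,w^{p-1}$. So $S$ is a noetherian local ring of dimension $d$.

Grade $T$ by $\mathbb Z/p$, with $B$ in degree $0$ and $w$ in degree $1$. Then $S$ is a graded subring and $S_0=A$.

Since $D(B)\subset\mathfrak m$, the ideal $\mathfrak mT$ is $D$-stable. Put $\mathfrak n=S\cap\mathfrak mT$, a homogeneous ideal. Lemma 2.1(iii) gives $\mathfrak mT=\mathfrak nT$ and
$$\bigoplus_{j=0}^{p-1}(S/\mathfrak n)\,w^j=T/\mathfrak mT=\bigoplus_{j=0}^{p-1}k\,w^j .$$
On $kw^j$ the operator $D$ is multiplication by $-j$. It kills $S/\mathfrak n$, so $S/\mathfrak n\subset k$. The displayed equality then forces $S/\mathfrak n=k$.

Thus $\mathfrak n$ is the maximal ideal of $S$. The $T$-module $\mathfrak n\otimes_ST=\mathfrak mT$ is generated by $d$ elements, so $\dim_k\mathfrak n/\mathfrak n^2\le d$. Hence $S$ is regular.

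Choose homogeneous regular parameters $x_iw^{b_i}$ of $S$, with $x_i\in B$ and $0\le b_i<p$. The $x_i$ generate $\mathfrak mT$, so they generate $\mathfrak m$. The invariance of $x_iw^{b_i}$ says that $\sigma(x_i)=(1+e)^{b_i}x_i$. ∎

**Proof of Theorem B.** Here $e$ is again a greatest common divisor of $I$, and $D(B)\subset\mathfrak m$. By (2.1), $D$ preserves every $\mathfrak m^n$. It induces a $k$-linear operator $\bar D$ of degree zero on $\operatorname{gr}B=\operatorname{Sym}(\mathfrak m/\mathfrak m^2)$, which is $\varphi$ in degree one. There are two cases.

- If $e\in\mathfrak m$, then $\bar D$ is a derivation, by (2.1).
- If $e$ is a unit, then $\bar D=\bar e^{-1}(\sigma-1)$, so $\bar D^p=0$.

**(1)⇒(2).** We must have $e\in\mathfrak m$. Let $\xi$ be an eigenvector of $\varphi$ over $\bar k$ with eigenvalue $\gamma\neq0$. Then $\bar D(\xi^n)=n\gamma\,\xi^n$ for all $n\geq 0$. Since $\bar\chi(\bar D)=0$, the monic polynomial $\bar\chi$ of degree $p$ vanishes on $\mathbb F_p\gamma$. We obtain the Tate–Oort equation
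$$\bar\chi(Z)=Z^p-\lambda Z,\qquad\lambda=\gamma^{p-1}\ne0 .$$
In particular $A[Z]/(\chi)$ is finite étale over $A$. Let $A'$ be its localization at a maximal ideal not containing $Z$. The image $a\in A'$ of $Z$ is a unit and a root of $\chi$.

Put $B'=A'\otimes_AB$. The residue extension of $A\subset B$ is purely inseparable, since $\operatorname{Nm}(b)\equiv b^p \pmod{\mathfrak m}$. The residue extension of $A\to A'$ is separable. As $B'$ is integral over $A'$, it follows that $B'$ is local. It is essentially étale over $B$, hence regular with maximal ideal $\mathfrak mB'$. By flatness, $(B')^\sigma=A'$.

Since $\chi(a)=0$, the operator $D$ has an eigenvector $f\in\operatorname{Frac}(A')\otimes_KL$ with eigenvalue $a$. After multiplying by an element of $A'$, we may assume that $f\in B'$. Then $\sigma(f)=(1+ae)f$ and $(\sigma-1)B'\subset ae\,\mathfrak mB'$. Proposition 3.1, applied to $ae$ and $f$, gives (2). It also gives $\varphi(x_i)=\bar a\,b_ix_i$, which proves the last assertion of the theorem.

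**(2)⇒(3).** A $\mu_p$-quotient singularity is log regular for the log structure given by the monomials of degree zero in the homogeneous parameters. This is standard; see [Ka] and [To, §1].

**(3)⇒(4).** This implication is known; we recall the argument. By Kato's structure theorem [Ka, Theorem 3.2], the completion of a log regular local ring of residue characteristic $p$ has the form $C[[M]]/(\vartheta)$. Here $C$ is a Cohen ring, $M$ is a fine, saturated, sharp monoid, and $\vartheta$ has constant term $p$. Write $M=\mathbb N^n\cap H$ for a subgroup $H\subset\mathbb Z^n$. Then $C[[M]]/(\vartheta)$ is a direct summand of the regular ring $\Omega=C[[\mathbb N^n]]/(\vartheta)$.

So $A\to\Omega$ is pure, and in particular $A$ is noetherian. Let $A\subset A_1$ be a finite extension. Then $\Omega\to\Omega\otimes_AA_1$ is finite, and it is injective because it is surjective on spectra and $\Omega$ is reduced. It splits by the direct summand theorem [Ho], [An], which says that regular rings are splinters. Hence $A\to A_1$ is pure. Its cokernel is finitely presented, so it splits.

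**(4)⇒(5).** Since $A$ is normal and noetherian and $L/K$ is separable, $B$ is finite over $A$.

**(5)⇒(1).** Let $\theta\in\operatorname{End}_A(B)$ be an idempotent with kernel $A$. As $\theta(1)=0$, Theorem 2.2 gives $\theta=\sum_{i\ge1}c_iD^i$ with $c_i\in B$.

Suppose that $\varphi$ is nilpotent. In both cases above, $\bar D$ is then nilpotent on every $\mathfrak m^n/\mathfrak m^{n+1}$. So is $\theta$, which acts there as $\sum_{i\geq1}\bar c_i\bar D^i$. Thus $\theta$ is both nilpotent and idempotent on every $B/\mathfrak m^n$. Hence $\theta(B)\subset\bigcap_n\mathfrak m^n=0$. This gives $A=B$, a contradiction. ∎

## 4. Surfaces

In this section we assume the hypotheses of Theorem C. The canonical map $W(k)\to B$ is $\sigma$-invariant, so $A$ has residue field $k$. Finitely many elements of $\mathfrak m_A$ generate an $\mathfrak m$-primary ideal. So $B$ is finite over the image of a power series ring over $W(k)$, and this image lies in $A$. In particular $A$ is noetherian and $B$ is finite over $A$.

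A *model* is a scheme $X$ obtained from $\operatorname{Spec}B$ by successively blowing up fixed closed points. The automorphism $\sigma$ acts on $X$ and preserves every exceptional curve. For a fixed closed point $q\in X$, let $I_q,J_q,D_q,\varphi_q$ be the objects attached to $\mathcal O_{X,q}$. For regular parameters $x,y$ at $q$ we have
$$J_q=(D_qx,\,D_qy).\tag{4.1}$$
This follows from Nakayama's lemma, because $\mathcal O_{X,q}=A+Ax+Ay+\mathfrak m_q^2$ and $D_q(\mathfrak m_q^2)\subset\mathfrak m_qJ_q$.

Call $q$ *special* if it is fixed and $I_q$ is not principal. Call it *bad* if moreover $\varphi_q$ is nilpotent. By Theorems A and B, the singular points of $X/\sigma$ are the images of the special points, and the non-toric ones are the images of the bad points. Let $\mu_q$ be the colength of $J_q$ if $q$ is special, and let $\mu_q=0$ otherwise.

For an exceptional curve $E$, let $\epsilon_E$ be the ramification index of $X\to X/\sigma$ along $E$.

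**Lemma 4.1.**

(i) *A special point $q$ is not bad if and only if $\mu_q=1$. Its image then has type $\frac1p(b_1,b_2)$ with $b_1b_2\ne0$.*

(ii) *We have $\epsilon_E\in\{1,p\}$. If $z$ is an equation of $E$ at a fixed closed point $q\in E$, then $\epsilon_E=1$ if and only if $z$ divides $D_qz$.*

*Proof.* (i) By (4.1), $\mu_q=1$ means that $\varphi_q$ is invertible, and then $q$ is not bad. If $q$ is not bad, then after an étale extension we have parameters as in Proposition 3.1. If some $b_i$ were zero, then $I_q$ would be principal by (4.1). So $\varphi_q$ is invertible.

(ii) Lemma 2.1 applies to $D_q$ on the discrete valuation ring $\mathcal O_{X,E}$. So this ring is free of rank $p$ over its invariants, and $\epsilon_E$ divides $p$. Its maximal ideal is generated by invariants if and only if it is $D_q$-stable, by Lemma 2.1(iii). ∎

Now let $q$ be special, with regular parameters $x,y$. Put
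$$P=D_qx,\qquad Q=D_qy,\qquad R=xQ-yP,\qquad \nu=\min(\operatorname{ord}_qP,\operatorname{ord}_qQ)\geq1 .$$
Let $\bar R$ be the class of $R$ in $\mathfrak m_q^{\nu+1}/\mathfrak m_q^{\nu+2}$. It is a binary form of degree $\nu+1$ on the exceptional line $E$ of the blow-up of $q$.

For $q'\in E$, let $i_{q'}$ be the colength at $q'$ of the weak transform of $J_q$. Where $x$ is an equation of $E$, this is the ideal $(P/x^\nu,Q/x^\nu)$. Max Noether's formula, applied to two generators of $J_q$ of order $\nu$, gives
$$\sum_{q'\in E}i_{q'}=\mu_q-\nu^2.\tag{4.2}$$

**Lemma 4.2.**

(a) *If $\bar R\ne0$, then $\epsilon_E=1$ and $\mu_{q'}=i_{q'}+\operatorname{ord}_{q'}\bar R$ for all closed points $q'\in E$.*

(b) *If $\bar R=0$, then the degree $\nu$ parts of $P,Q$ are $xH,yH$ for a nonzero form $H$ of degree $\nu-1$, and $\mu_{q'}=i_{q'}-\operatorname{ord}_{q'}H$ for all closed points $q'\in E$.*

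*In both cases $\sum_{q'\in E}\mu_{q'}\equiv\mu_q+1\pmod2$.*

*Proof.* By symmetry we may work in the chart with coordinate $y_1=y/x$. Put $\tilde P=P/x^\nu$ and $\tilde R=R/x^{\nu+1}$. Since $Q/x^\nu=y_1\tilde P+\tilde R$, the weak transform of $J_q$ is $(\tilde P,\tilde R)$.

Let $e_q$ be the denominator of $D_q$. Then $\sigma$ acts on $\mathfrak m_q/\mathfrak m_q^2$ as $1+\bar e_q\varphi_q$. If $q'$ is not fixed, then $\nu=1$ and $q'$ is not an eigendirection of $\varphi_q$. So $\bar R=x\varphi_q(y)-y\varphi_q(x)$ does not vanish at $q'$, and all terms in (a) are zero.

Let $q'$ be fixed. Then $\sigma(x)/x$ is a unit at $q'$, and $\sigma y_1-y_1=e_qR/(x\,\sigma(x))$. Hence
$$I_{q'}=e_q\,(P,\ R/x^2)=e_q\,x^{\nu-1}(x\tilde P,\ \tilde R).$$

In case (a), $x\nmid\tilde R$. So $J_{q'}=(x\tilde P,\tilde R)$, and $D_{q'}x=x\tilde P$ up to a unit. Additivity of intersection numbers gives the formula for $\mu_{q'}$. Lemma 4.1(ii), applied at a zero of $\bar R$, gives $\epsilon_E=1$.

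In case (b), $\tilde R=xR'$ for some $R'$, and $\tilde P$ restricts to $H(1,y_1)\neq0$ on $E$. So $J_{q'}=(\tilde P,R')$, and additivity gives $i_{q'}=\operatorname{ord}_{q'}H+\mu_{q'}$.

By (4.2), the sum of the $\mu_{q'}$ is $\mu_q-\nu^2+\nu+1$ in case (a), and $\mu_q-\nu^2-\nu+1$ in case (b). ∎

**Proof of Theorem C.** Each blow-up produces finitely many special points. If the process does not stop, there is therefore an infinite sequence of bad points $q_0,q_1,\dots$, with $q_{j+1}$ on the exceptional curve of $q_j$. Let $\mu_j,\nu_j$ be their invariants. Let $n_j\in\{0,1,2\}$ be the number of exceptional curves through $q_j$ with $\epsilon=1$. We study the integer $\mu_j-n_j\geq-1$.

*Suppose that $q_j$ is in case (b).* Then $\nu_j\geq2$, since otherwise $\varphi_{q_j}$ would be a nonzero scalar. So $\mu_{j+1}\le\mu_j-4$, and
$$\mu_{j+1}-n_{j+1}\le\mu_j-n_j-2 .$$

*Suppose that $q_j$ is in case (a).* The new curve $E$ has $\epsilon_E=1$. The strict transforms of the $n_j$ old curves meet $E$ transversally, in $n_j$ distinct fixed points. These points are special by (4.1) and Lemma 4.1(ii). Every special point of $E$ is a zero of $\bar R$, since $\tilde R\in J_{q'}$.

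Exactly $n_{j+1}-1$ of these $n_j$ points equal $q_{j+1}$. So $\bar R$ has at least $n_j-n_{j+1}+1\geq0$ zeros other than $q_{j+1}$. This gives $\operatorname{ord}_{q_{j+1}}\bar R\le\nu_j-n_j+n_{j+1}$. By (4.2) and Lemma 4.2(a),
$$\mu_{j+1}-n_{j+1}\le\mu_j-n_j-\nu_j(\nu_j-1).$$

It follows that for all large $j$ we are in case (a) with $\nu_j=1$. Then $\varphi_{q_j}$ is nonzero and nilpotent, so it has a single eigendirection. Thus $q_{j+1}$ is the only zero of $\bar R$, and $n_{j+1}=n_j+1$. This cannot hold for all large $j$, because $n_j\le2$. ∎

**Proposition 4.3.** *Let $X$ be a model without bad points. Suppose that it has $t$ special points and $N$ exceptional curves, of which $r$ have $\epsilon=p$. Then the exponent of $A$ is*
$$s=t+2r-N .$$
*Moreover, $s\equiv\operatorname{length}(B/J)\pmod2$.*

*Proof.* Let $\pi\colon X\to Y=X/\sigma$ be the quotient map. The normal surface $Y$ is proper and birational over $\operatorname{Spec}A$. Its exceptional curves are the images $C_i$ of the exceptional curves $E_i$ of $X$.

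By Lemma 4.1(i), $Y$ has exactly $t$ singular points, each of type $\frac1p(1,b)$ with $b\neq0$. Each is resolved by a Hirzebruch–Jung chain, whose intersection matrix has determinant $\pm p$. (For toric resolution in mixed characteristic, see [Ka, §10].) This gives a resolution $\tilde Y$ of $\operatorname{Spec}A$.

The rational pullback of $C_i$ to $\tilde Y$ is orthogonal to these chains. It differs from the strict transform of $C_i$ by a rational combination of their components. So the determinant for $\tilde Y$ is $\pm p^t\det(C_i\cdot C_j)$.

We have $\pi^*C_i=\epsilon_{E_i}E_i$. The projection formula gives
$$p\,(C_i\cdot C_j)=\epsilon_{E_i}\epsilon_{E_j}(E_i\cdot E_j).$$
Since $X$ is obtained by point blow-ups, $\det(E_i\cdot E_j)=\pm1$. Hence $\det(C_i\cdot C_j)=\pm p^{2r-N}$, which proves the formula.

For the congruence, take the model of Theorem C. By Lemma 4.2, each of its $N$ blow-ups changes the parity of $\sum_q\mu_q$. This sum starts at $\operatorname{length}(B/J)$ and ends at $t$, by Lemma 4.1(i). So $s\equiv t-N\equiv\operatorname{length}(B/J)\pmod 2$. ∎

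## 5. Proof of Theorem D

### The obstruction for $p=2$

Let $\sigma$ be a $k$-linear involution of $k[[u,v]]$ in characteristic $2$, ramified precisely at the origin. We can take $e=1$. Then $J=(P,Q)$ with $P=\sigma u+u$ and $Q=\sigma v+v$, and both elements are invariant.

The ring $B$ is free over $k[[P,Q]]$ of rank $\operatorname{length}(B/J)$. Since $k[[P,Q]]\subset A$, this rank is divisible by $[L:K]=2$. By Proposition 4.3, $s$ is even.

### Two families of actions

Let $g\geq1$ be prime to $p$. We construct an action $(+)$ with exponent $g-1$ and, for odd $p$, an action $(-)$ with exponent $g+1$. This suffices. The first family gives every $s\geq0$ with $p\nmid s+1$, which for $p=2$ means every even $s$. If $p$ is odd and $p\mid s+1$, then $g=s-1$ is positive and prime to $p$, and the second family applies. (The exponents of the second family were already known. We include it for completeness.)

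Choose $\alpha>p$ with $g\alpha\equiv\pm1\pmod p$, according to the case, and put $\beta=\alpha+p$. Then $\alpha$ and $\beta$ are coprime and prime to $p$, and $\alpha<\beta<2\alpha$. Define integers $1\le m<n$ and elements $a,b\in k[[x,y]]$ by
$$\begin{aligned}(+)\qquad&g\alpha=pm+1,\quad g\beta=pn+1,\quad a=y^m,\quad b=x^n;\\(-)\qquad&g\alpha=pm-1,\quad g\beta=pn-1,\quad a=x^n,\quad b=y^m.\end{aligned}$$
Put
$$B=k[[x,y]][u,v]\big/\bigl(u^p-a^{p-1}u-x,\ \ v^p-b^{p-1}v-y\bigr).$$
This is a complete local ring of dimension two with maximal ideal $(u,v)$, so $B=k[[u,v]]$. Let $\sigma$ fix $k[[x,y]]$, and let $\sigma u=u+a$ and $\sigma v=v+b$. Then $\sigma$ has order $p$, and $I=(a,b)$ is $\mathfrak m$-primary. The elements $x,y$ are the norms of $u,v$, so they lie in $\mathfrak m^p$.

Put $U=a/u$ and $V=b/v$, so that $\sigma u=(1+U)u$ and $\sigma v=(1+V)v$. Then $x=u^p(1-U^{p-1})$ and $y=v^p(1-V^{p-1})$. Hence
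$$\begin{aligned}(+)\qquad&U=\frac{v^{g\alpha}}{uv}(1-V^{p-1})^m,&&V=\frac{u^{g\beta}}{uv}(1-U^{p-1})^n;\\(-)\qquad&U=u^{g\beta}(1-U^{p-1})^n,&&V=v^{g\alpha}(1-V^{p-1})^m.\end{aligned}\tag{5.1}$$

### The model

Let $X\to\operatorname{Spec}B$ be the minimal sequence of point blow-ups that makes $\zeta=u^\beta/v^\alpha$ a morphism to $\mathbb P^1$. It is the toric modification given by the Euclidean algorithm. The preimage of $uv=0$ is a chain $E_0,E_1,\dots,E_N,E_{N+1}$, where $E_0$ and $E_{N+1}$ are the strict transforms of $u=0$ and $v=0$.

Put $\rho_i=(\operatorname{ord}_{E_i}u,\operatorname{ord}_{E_i}v)$. Consecutive vectors form a basis of $\mathbb Z^2$. Since $\alpha<\beta<2\alpha$, we have
$$\rho_0=(1,0),\quad\rho_1=(1,1),\quad\rho_c=(\alpha,\beta),\quad\rho_N=(1,2),\quad\rho_{N+1}=(0,1)$$
for some $1<c<N$. The function $\zeta$ is a coordinate on $E_c$. It is identically $0$ on $E_i$ for $i<c$, and identically $\infty$ for $i>c$.

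The first two centres are fixed by $\sigma$, because $\sigma$ is trivial on $\mathfrak m/\mathfrak m^2$. Each later centre is the intersection of two exceptional curves, so it is fixed too. Thus $X$ is a model.

Call the points $E_i\cap E_{i+1}$ *corners*. The two with $i=0,N$ are *end corners*, and the other $N-1$ are *inner corners*.

### Its special points

Let $q\in E_i$ be a closed point, with $1\le i\le N$. In case $(+)$, assume for now that $q$ is not an end corner.

The functions $U,V$ are regular at $q$ and vanish on the exceptional curves through $q$. In case $(-)$ this holds because $U,V\in\mathfrak m$. In case $(+)$ it holds because $a\in\mathfrak m^2$, $b\in\mathfrak m^3$, and $\operatorname{ord}u\le\operatorname{ord}v\le2\operatorname{ord}u$ along each exceptional curve.

By (5.1), $U/V$ is $\zeta^{\mp g}$ times a unit that equals $1$ on those curves. So one of $U,V$, call it $h$, divides the other at $q$. The vector $\omega=(U/h,V/h)$ does not vanish at $q$. Its direction along the exceptional fibre is $[\zeta^{\mp g}:1]$.

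Choose a neighbour $E_j$ of $E_i$, passing through $q$ if $q$ is a corner. Let $z_1,z_2$ be the Laurent monomials in $u,v$ dual to the basis $\rho_i,\rho_j$. They are coordinates on a chart containing $q$, in which $E_i=\{z_1=0\}$ and $E_j=\{z_2=0\}$. Since $\sigma$ multiplies $u$ and $v$ by $1+U$ and $1+V$, we have
$$\sigma z_l-z_l=h\,z_l\,\eta_l\quad(l=1,2),\qquad\text{where}\quad\omega\equiv\eta_1\rho_i+\eta_2\rho_j\pmod h .$$
So $\sigma$ fixes $E_i$ pointwise, and (4.1) gives
$$I_q=h\,(z_1\eta_1,\ z_2\eta_2).$$
At least one of $\eta_1,\eta_2$ is a unit at $q$.

Call $E_i$ *radial* if $\omega$ is proportional to $\rho_i \bmod p$ along all of $E_i$, that is, if $z_1\mid\eta_2$. The curve $E_c$ is not radial. Neither are $E_1$ and $E_N$. Indeed, the directions of $\omega$ on them are $[1:0]$ and $[0:1]$ in case $(+)$, and $[0:1]$ and $[1:0]$ in case $(-)$, where $p$ is odd. Two adjacent curves cannot both be radial. We now list the possibilities.

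- **$E_i$ is radial.** Then $I_q=(hz_1)$ at all its points, corners included. So none of them is special, and $\epsilon_{E_i}=p$ by Lemma 4.1(ii).
- **$E_i$ is not radial and $q$ is not a corner.** Then $z_2$ is a unit, $J_q=(z_1\eta_1,\eta_2)$, and $\epsilon_{E_i}=1$. The point $q$ is special exactly when $\omega(q)$ is proportional to $\rho_i$. This happens only for $i=c$, at the $g$ solutions of $\zeta^{\mp g}=\alpha/\beta$. These are simple zeros of $\eta_2|_{E_c}$, because $p\nmid g\alpha\beta$. So $J_q=\mathfrak m_q$ at each of them.
- **$q$ is an inner corner on no radial curve.** Then $\omega(q)$ is proportional to neither $\rho_i$ nor $\rho_j$; for $E_c$ this uses $p\nmid\alpha\beta$. So $\eta_1,\eta_2$ are both units, and $J_q=\mathfrak m_q$.

Thus the radial curves are exactly the $r$ curves with $\epsilon=p$. Apart from the end corners, there are $g+(N-1-2r)$ special points. None of them is bad, by Lemma 4.1(i).

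### The end corners

*Case $(-)$.* At the two end corners, $\omega$ equals $(0,1)=\rho_1-\rho_0$ and $(1,0)=\rho_N-2\rho_{N+1}$. Since $p$ is odd, $\eta_1$ and $\eta_2$ are units at both. So both are special, with $J_q=\mathfrak m_q$. Thus $t=g+N+1-2r$, and Proposition 4.3 gives $s=g+1$.

*Case $(+)$.* At $E_0\cap E_1$, the elements $v$ and $z=u/v$ are regular parameters, and
$$\sigma z-z=\frac{a/v-zV}{1+V}.$$
Here $V\in(v^{pn-1})$, and $a$ is $v^{pm}$ times a unit. Since $m<n$, the element $\sigma z-z$ is $v^{pm-1}$ times a unit. It divides $\sigma v-v=b$, so this corner is not special.

At $E_N\cap E_{N+1}$, the elements $u$ and $z=v/u^2$ are regular parameters, and
$$\sigma z-z=\frac{b/u^2-z(2U+U^2)}{(1+U)^2}.$$
By (5.1), $\operatorname{ord}_{E_N}a=2pm$. So $U\in(u^{2pm-1})$, and $b$ is $u^{pn}$ times a unit. The inequality $\beta<2\alpha$ gives $pn-2<2pm-1$. Hence $\sigma z-z$ is $u^{pn-2}$ times a unit. It divides $\sigma u-u=a$, so this corner is not special either.

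Thus $t=g+N-1-2r$, and Proposition 4.3 gives $s=g-1$. This proves Theorem D. ∎

**Remark 5.1.** The obstruction for $p=2$ is special to equal characteristic. Let $B=W(k)[[x,y]]/(y^2-x^2y+2)$, with $\sigma x=-x$ and $\sigma y=x^2-y$. Then
$$I=(2x,\ x^2-2y)=\bigl(xy(x^2-y),\ x^2-x^2y^2+y^3\bigr)$$
has colength $3+2+2=7$. The action is ramified precisely at the origin, and its exponent is odd by Proposition 4.3.
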